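\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{An application of Hoffman graphs to Babai's conjecture on primitive coherent configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Babai's minimal degree conjecture for primitive coherent configurations of any fixed rank, in the form that allows for Eberhard's examples. In such a configuration, either every nontrivial automorphism moves a proportion of the vertices bounded below in terms of the rank, or the configuration lies between a Cameron scheme and a direct power of a Johnson scheme. This was known for rank at most $4$ and for distance-regular graphs. The proof also shows that Cameron schemes on large ground sets are determined by their intersection numbers.\\[7pt]
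{2020 Math. Subj. Class.:} 05E30, 05C75, 05C50, 20B25.
\end{abstract}

\section{Introduction}\label{intro}
Babai \cite{B2014} proved that a nontrivial automorphism of a large primitive strongly regular graph moves at least one eighth of the vertices, unless the graph or its complement is a square grid or a triangular graph. He conjectured that a linear bound holds for all primitive coherent configurations other than the Cameron schemes (see \cite{K2021,K4}). Kivva established such a bound for distance-regular graphs of bounded diameter \cite{K2021} and for configurations of rank $4$ \cite{K4}. To our knowledge, the problem was open for every rank $r\geq5$. Our main result settles it for each fixed rank. (Definitions are collected in Section \ref{prel}.)

\begin{thm}\label{main}
For every integer $r\geq2$ there exists $\gamma_r>0$ with the following property. Let $\mathfrak X$ be a primitive coherent configuration of rank at most $r$ on $n$ vertices. If some nontrivial automorphism of $\mathfrak X$ moves fewer than $\gamma_rn$ vertices, then $\mathfrak X$ is a Cameron sandwich.
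\end{thm}

\begin{remark}
\begin{itemize}
\item[$(i)$] A Cameron sandwich with parameters $(q,k,d)$ has a nontrivial automorphism moving at most $2kn/q$ vertices, so these exceptions are needed. Eberhard \cite{E2023} found primitive sandwiches of bounded rank that do not come from a group. Hence the list of exceptions in the original conjecture has to be enlarged, as he proposed.
\item[$(ii)$] Primitivity is needed. The $2$-clique extension of a square grid gives a configuration of rank $4$ with an automorphism that moves two vertices.
\item[$(iii)$] The strongest form of the conjecture asks for a constant that does not depend on the rank. We do not prove this. For distance-regular graphs of unbounded diameter, Pyber and Skresanov \cite{PS} obtained a bound that is linear up to a power of $\log n$.
\end{itemize}
\end{remark}

One reason for interest in this problem comes from permutation groups. Primitive groups of small minimal degree were determined by Liebeck \cite{L1984} and by Liebeck and Saxl \cite{LS1991}, following Cameron \cite{C1981}, by means of the classification of finite simple groups. Theorem \ref{main} gives a combinatorial explanation in bounded rank. It does not use the classification, and a single automorphism takes the place of a transitive group.

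A second reason is the problem of recognizing the classical association schemes from their intersection numbers. Our proof also yields the following result.

\begin{thm}\label{second}
Fix $k,d\geq1$ and let $q$ be sufficiently large. A coherent configuration with the same intersection numbers as a primitive Cameron sandwich with parameters $(q,k,d)$ is itself a Cameron sandwich with these parameters. In particular, the Cameron scheme $C(q,k,d)$ is determined by its intersection numbers.
\end{thm}

For the Hamming schemes ($k=1$) and the Johnson schemes ($d=1$), the last statement is known in sharp form \cite{Sh1959,Eg1981,N1985,T1986}.

We start from the approach of Yang, Abiad and Koolen \cite{YAK}. With the Grassmann graphs in view (see \cite{GK}), they studied graphs cospectral with the $2$-clique extension of a grid by representing large cliques as fat vertices of a Hoffman graph and then counting. There, as in \cite{H1977,WN1995,KKY}, the fat vertices come from a bound on the smallest eigenvalue together with Ramsey theory. We obtain them from the automorphism instead. Large cliques in the union of the non-dominant colors were used earlier by Sun and Wilmes \cite{SW}, and clique geometries are also central in \cite{K2021,K4}. The new step is to find a vertex at which the automorphism exchanges just one fat neighbor. This vertex and its image have several extremal properties, which we express through intersection numbers and so transfer to all pairs of the same color.

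Section \ref{prel} contains definitions and conventions. In Section \ref{hoff} we construct the Hoffman graph, which turns the vertices into blocks of a uniform hypergraph. In Section \ref{dense} we show that this hypergraph is dense, and in Section \ref{lines} we determine its local structure. Section \ref{finish} completes the proofs of both theorems.

\section{Preliminaries}\label{prel}
\subsection{Coherent configurations}
A \emph{coherent configuration} on a set $V$ of $n$ vertices is a partition of $V\times V$ into \emph{colors} with the following properties. The diagonal is a union of colors, the transpose of a color is a color, and for any colors $c,c'$ the number of $z$ with $(x,z)\in c$ and $(z,y)\in c'$ depends only on the color of $(x,y)$. These numbers are the \emph{intersection numbers}, and the number of colors is the \emph{rank}. An \emph{automorphism} is a permutation of $V$ that preserves each color. The configuration is \emph{primitive} if the diagonal is a single color and every other color is a connected digraph.

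We consider only primitive configurations. For a union of colors $C$, put $C(x)=\{z:(x,z)\in C\}$. All in-degrees and out-degrees of $C$ equal the \emph{valency} $v_C=|C(x)|$. We write $A_c$ for the adjacency matrix of the color $c$. The real matrices that are constant on each color form an algebra $\mathcal A$, which is closed under transposition. An all-one matrix is denoted by $J$, and $\|M\|$ is the Frobenius norm of $M$.

The next lemma is standard. Part $(iii)$ is a version of Babai's argument with distinguishing numbers \cite{B1981}.

\begin{lema}\label{prim}
In a primitive coherent configuration of rank at most $r$ the following hold.
\begin{itemize}
\item[$(i)$] For every non-diagonal color $c$, each vertex can be reached from each other vertex by a directed $c$-path of length less than $r$.
\item[$(ii)$] An equivalence relation that is a union of colors is either equality or $V\times V$.
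\item[$(iii)$] If $C$ is a union of colors and $x\neq x'$, then $2v_C(1-v_C/n)\leq r\,|C(x)\triangle C(x')|$.
\end{itemize}
\end{lema}
\begin{proof}
A connected digraph with equal in-degrees and out-degrees is strongly connected. The directed distance from $y$ to $z$ depends only on the color of $(y,z)$, so it takes at most $r$ values. This gives $(i)$, and $(ii)$ follows.

The number $|C(y)\triangle C(z)|$ depends only on the color of $(y,z)$ and satisfies the triangle inequality. By $(i)$, it is at most $r\,|C(x)\triangle C(x')|$. Its average over all $y,z$ is $2v_C(1-v_C/n)$.
\end{proof}

\begin{defi}
Let $P_1,\ldots,P_d$ be disjoint sets of size $q>2k$, and let $V$ consist of the subsets of their union that have exactly $k$ elements in each $P_i$. The \emph{profile} of $(x,y)\in V\times V$ is $(|x\cap y\cap P_i|)_{i=1}^d$. The \emph{Cameron scheme} $C(q,k,d)$ colors each pair by its profile taken up to order.

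A \emph{Cameron sandwich} with parameters $(q,k,d)$ is, up to isomorphism, a coherent configuration on $V$ in which the profile determines the color, and the color determines the profile up to order.
\end{defi}

Thus $C(q,k,1)$ is a Johnson scheme, $C(q,1,d)$ is a Hamming scheme, and $C(q,1,2)$ is the scheme of the $q\times q$-grid.

\subsection{Hoffman graphs}
A \emph{Hoffman graph} \cite{WN1995} is a graph whose vertices are labeled \emph{slim} or \emph{fat}, so that the fat vertices are pairwise nonadjacent and each has a slim neighbor. The slim vertices induce its \emph{slim graph}. Let $N$ be the $(0,1)$-matrix of adjacencies between slim vertices (rows) and fat vertices (columns). Then $(NN^T)_{xy}$ is the number of common fat neighbors of $x$ and $y$.

\subsection{Asymptotic conventions}
From now on we fix $r$ and a sequence of primitive coherent configurations $\mathfrak X$ of rank at most $r$. Each of them has a nontrivial automorphism $\sigma$ whose set $S$ of moved vertices satisfies $|S|=o(n)$. In particular $n\to\infty$. We will show that infinitely many terms are Cameron sandwiches. This proves Theorem \ref{main}: if no $\gamma_r$ existed, there would be such a sequence without any Cameron sandwich.

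We may pass to subsequences and discard finitely many terms. So we assume that the rank is constant, that the colors carry fixed labels, and that each of the finitely many bounded parameters introduced below converges. The symbols $o$, $O$ and $\Omega$ refer to the sequence. All estimates are uniform in the vertices, cliques and colors involved.

\section{The Hoffman graph of the configuration}\label{hoff}
If $z$ is fixed by $\sigma$, then $(x,z)$ and $(\sigma x,z)$ have the same color. Hence every union of colors $C$ satisfies
\begin{equation}\label{supp}
C(x)\triangle C(\sigma x)\subseteq S.
\end{equation}

\begin{lema}\label{dom}
One color has valency $n-o(n)$.
\end{lema}
\begin{proof}
Take a color $c$ with $v_c\geq n/r$. Applying (\ref{supp}) and Lemma \ref{prim} $(iii)$ to a vertex $x\in S$ gives $v_c(1-v_c/n)=o(n)$.
\end{proof}

This color is unique and therefore symmetric. We call two vertices \emph{far} if they form a pair of this color, and \emph{near} otherwise. So every vertex is near to itself. Let $\Gamma$ be the graph joining distinct near vertices, let $\Gamma[x]$ be the set of vertices near to $x$, and put $\kappa=|\Gamma[x]|=o(n)$.

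If $\kappa=1$, then $\mathfrak X=C(n,1,1)$ and we are done. So let $\kappa>1$. Then $n\leq\kappa^r$ by Lemma \ref{prim} $(i)$, and $\kappa\to\infty$.

For $(x,y)\in c$ put $\lambda_c=|\Gamma[x]\cap\Gamma[y]|$, and write $\mu$ for this number when $x,y$ are far. Counting walks of length two from a vertex gives
\begin{equation}\label{mu}
\mu\leq\frac{\kappa^2}{n-\kappa}=o(\kappa).
\end{equation}
By (\ref{supp}) and Lemma \ref{prim} $(iii)$,
\begin{equation}\label{inS}
|\Gamma[x]\cap S|\geq|\Gamma[x]\setminus\Gamma[\sigma x]|\geq\frac{\kappa}{2r}\qquad(x\in S).
\end{equation}

Call the nonzero limits of the ratios $\lambda_c/\kappa$ the \emph{types}. Fix $\varepsilon>0$ smaller than $1/(2r)$ and smaller than every type. A \emph{large clique} is a maximal clique of $\Gamma$ with at least $\varepsilon\kappa/2$ vertices. A set of vertices is \emph{almost complete} if it contains $o(\kappa^2)$ far pairs.

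\begin{lema}\label{cliques}
\begin{itemize}
\item[$(i)$] A vertex outside a large clique $Q$ is near to at most $\mu$ vertices of $Q$. Two large cliques share at most $\mu$ vertices, and each vertex lies in $O(1)$ large cliques.
\item[$(ii)$] If $W$ is almost complete and $|W|\geq\varepsilon\kappa$, then some large clique contains all but $o(\kappa)$ vertices of $W$.
\end{itemize}
\end{lema}
\begin{proof}
$(i)$ A vertex $v\notin Q$ is far from some $w\in Q$, and $Q\subseteq\Gamma[w]$. This gives the first two statements. If $x$ lies in $j$ large cliques, then $j\varepsilon\kappa/2-\binom j2\mu\leq\kappa$. By (\ref{mu}), this fails for $j=\lceil4/\varepsilon\rceil$.

$(ii)$ All but $o(\kappa)$ vertices of $W$ are near to at least two thirds of $W$. Any two such vertices have at least $|W|/3>\mu$ common near vertices, so they are near. Extend this clique to a maximal one.
\end{proof}

\begin{lema}\label{types}
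Every large clique has order $(s+o(1))\kappa$ for some type $s$, which we call its type. The number $t_s(x,y)$ of large cliques of type $s$ containing $x$ and $y$ depends only on the color of $(x,y)$.
\end{lema}
\begin{proof}
Let $B_s$ be the union of the colors $c$ with $\lambda_c/\kappa\to s$. By (\ref{mu}), it contains no far pair. Fix $x$. There are at most $\kappa^2\mu=o(\kappa^3)$ triples $(y,u,v)$ in which $u,v\in\Gamma[x]$ are far and $y$ is near to both. So $W_y=\Gamma[x]\cap\Gamma[y]$ is almost complete for all but $o(\kappa)$ vertices $y\in\Gamma[x]$. Call these vertices good.

Let $Q$ be a large clique through $x$, and let $y\in Q$ be good. Then $Q\subseteq W_y$, and each vertex of $W_y\setminus Q$ is far from at least $|Q|-\mu$ vertices of $Q$. Hence $|W_y|=|Q|+o(\kappa)$. It follows that $Q$ has a type $s$, and that its good vertices lie in $B_s(x)$.

Conversely, let $y\in B_s(x)$ be good. By Lemma \ref{cliques} $(ii)$, some large clique $Q$ contains all but $o(\kappa)$ vertices of $W_y$. Both $x$ and $y$ are near to more than $\mu$ vertices of $Q$, so they lie in $Q$. By the previous paragraph, $Q$ has type $s$.

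Thus $B_s(x)$ differs in $o(\kappa)$ vertices from the union of the large cliques of type $s$ through $x$. By Lemma \ref{cliques} $(i)$, all vertices $x,y$ satisfy
\begin{equation}\label{round}
|B_s(x)\cap B_s(y)|=\big(t_s(x,y)+o(1)\big)s\kappa.
\end{equation}
The left side depends only on the color of $(x,y)$, and $t_s(x,y)$ is an integer.
\end{proof}

\begin{prp}\label{one}
\begin{itemize}
\item[$(i)$] All large cliques have the same type. Every vertex lies in the same number $t\geq2$ of them, and distinct vertices lie in distinct sets of large cliques.
\item[$(ii)$] There is a vertex $x_0\in S$ such that $\sigma$ moves exactly one of the large cliques through $x_0$.
\end{itemize}
\end{prp}
\begin{proof}
By (\ref{mu}), there are at most $|S|^2\mu=o(|S|\kappa^2)$ triples $(x,u,v)\in S^3$ in which $u,v$ are far and $x$ is near to both. So $W=\Gamma[x_0]\cap S$ is almost complete for some $x_0\in S$. By (\ref{inS}) and Lemma \ref{cliques} $(ii)$, large cliques exist.

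Let $Q$ be a large clique through $x_0$ with $\sigma Q\neq Q$. Its fixed vertices lie in $Q\cap\sigma Q$, so all but at most $\mu$ of its vertices lie in $W$. By Lemma \ref{cliques} $(i)$, two such cliques would produce $\Omega(\kappa^2)$ far pairs in $W$. Hence there is at most one.

Now let $s$ be the type of some large clique. By Lemma \ref{types}, every vertex lies in the same positive number of large cliques of type $s$. Moreover, lying in the same large cliques of type $s$ is an equivalence relation that is a union of colors. It contains no far pair, so it is equality by Lemma \ref{prim} $(ii)$. As $\sigma x_0\neq x_0$, some large clique of type $s$ through $x_0$ is moved.

This holds for every type that occurs. So only one type occurs, and $(ii)$ holds. Finally, $t\geq2$, because a large clique has more than one vertex.
\end{proof}

Let $\mathfrak h$ be the Hoffman graph with slim graph $\Gamma$ that has one fat vertex for each large clique, adjacent to the vertices of that clique. Let $N$ be its matrix from Section \ref{prel}. We call the fat vertices \emph{points} and denote their number by $m$. By Proposition \ref{one}, we can identify each slim vertex with its set of $t$ fat neighbors, and we then call it a \emph{block}. We may take $t$ to be constant. We write $x-a+b$ for $(x\setminus\{a\})\cup\{b\}$.

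The results above translate as follows.
\begin{itemize}
\item[(P1)] We have $NN^T\in\mathcal A$, so all $(x,y)\in c$ have the same intersection size $|c|:=|x\cap y|$. Far blocks are disjoint. If $b\notin x$, then some block through $b$ is far from $x$.
\item[(P2)] Every point lies in $(1+o(1))tn/m$ blocks, and $m\to\infty$.
\item[(P3)] The automorphism $\sigma$ acts on the blocks through a permutation of the points, which moves $o(m)$ points. The block $x_0$ contains exactly one moved point $a_0$, and $\sigma a_0\notin x_0$.
\end{itemize}
For the count in (P3), note that at least $n/m$ blocks through a moved point lie in $S$. So at most $t|S|m/n$ points are moved.

For the rest of the paper, $R$ denotes the color of $(x_0,\sigma x_0)$. Then $|R|=t-1$, and so $v_R\leq tm$.

\section{The number of blocks}\label{dense}
\subsection{Forbidding a second color of disjoint blocks}
For a color $c$, put $F_c=A_cN$. Its entry $f_c(x,b)$ is the number of blocks in $c(x)$ through the point $b$. By (P1), both $F_cN^T$ and $F_cF_c^T$ lie in $\mathcal A$.

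Call a block \emph{clean} if it contains no moved point other than possibly $a_0$. A clean block $z$ is fixed if $a_0\notin z$. Otherwise $\sigma z=z-a_0+\sigma a_0$.

\begin{lema}\label{spread}
Let $c$ be a color.
\begin{itemize}
\item[$(i)$] If $b\notin x$, then $f_c(x,b)=O(v_c/m)$.
\item[$(ii)$] All but $o(v_c)$ blocks in $c(x_0)$ are clean.
\end{itemize}
\end{lema}
\begin{proof}
By (P2), the nonnegative matrix $F_cN^T$ has row sums $O(v_cn/m)$. So its entry on far pairs is $O(v_c/m)$. Choose a block $y$ through $b$ that is far from $x$. Then $f_c(x,b)\leq(F_cN^T)_{xy}$, which gives $(i)$. For $(ii)$, sum this bound over the $o(m)$ moved points outside $x_0$.
\end{proof}

\begin{lema}\label{stable}
\begin{itemize}
\item[$(i)$] Disjoint blocks are far.
\item[$(ii)$] For any blocks $x,z$, there are only $o(m)$ blocks $x'\in R(x)$ such that $|x'\cap z|=|x\cap z|$ but $(x',z)$ and $(x,z)$ have different colors.
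\end{itemize}
\end{lema}
\begin{proof}
$(i)$ Let $|c|=0$. The clean blocks in $c(x_0)$ are fixed, so they lie in $c(\sigma x_0)$. Hence $|c(x_0)\triangle c(\sigma x_0)|=o(v_c)$, and Lemma \ref{prim} $(iii)$ gives $v_c=n-o(n)$.

$(ii)$ Let $c\neq c'$ be colors with $|c|=|c'|$, and put $p=|c(x_0)\cap c'(\sigma x_0)|$. A block $z$ in this intersection is not fixed. If it were clean, it would contain $a_0$ but not $\sigma a_0$, and we would have $|c'|=|c|-1$. So $p=o(v_c)$.

For $(x,z)\in c$, let $p'$ be the number of $x'\in R(x)$ with $(x',z)\in c'$. Counting all such triples $(x,x',z)$ gives $nv_cp'=nv_Rp$. Hence $p'=o(m)$.
\end{proof}

\subsection{A lower bound on the number of blocks}
We first show that a color treats all points of a block alike.

\begin{lema}\label{uniform}
For every color $c$, every block $x$ and every $a\in x$, we have $f_c(x,a)=(|c|/t+o(1))v_c$.
\end{lema}
\begin{proof}
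Write $f=f_c$, and note that $\sum_{u\in x}f(x,u)=|c|v_c$. Let $(x,x')\in R$, with $x'=x-a+a'$. Then
\begin{equation}\label{swap}
(F_cN^T)_{xx'}=|c|v_c-f(x,a)+f(x,a').
\end{equation}
By Lemma \ref{spread} $(i)$, it follows that $f(x,a)=\alpha+o(v_c)$, where $\alpha$ does not depend on the pair in $R$. The entry at $(x',x)$ shows in the same way that $f(x',a')=\alpha'+o(v_c)$, with $\alpha'$ independent of the pair.

Since $F_cF_c^T\in\mathcal A$, the sum $\sum_b(f(x,b)-f(x',b))^2$ over all points is the same for all pairs in $R$. The points outside $x\cup x'$ contribute $O(v_c^2/m)$ to it, and $a,a'$ contribute $\alpha^2+\alpha'^2+o(v_c^2)$. Therefore
$$\sum_{u\in x\cap x'}\big(f(x,u)-f(x',u)\big)^2$$
is the same for all pairs in $R$, up to $o(v_c^2)$. For $(x_0,\sigma x_0)$ it is zero, because $\sigma$ fixes the common points. So $f(x',u)=f(x,u)+o(v_c)$ whenever $(x,x')\in R$ and $u\in x\cap x'$.

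Now take any block $x$ and any $a\in x$. Follow an $R$-path of length less than $r$ from $x$ to a far block, and stop just before $a$ is first removed. Along the way $f(\cdot,a)$ changes by $o(v_c)$, and at the end it equals $\alpha+o(v_c)$. Hence $f(x,a)=\alpha+o(v_c)$. Summing over $a\in x$ gives the result.
\end{proof}

\begin{prp}\label{many}
We have $v_R=\Omega(m)$ and $n=\Omega(m^t)$. If $x$ and $y$ are disjoint blocks, then there is an $R$-path of length $t$ from $x$ to $y$.
\end{prp}
\begin{proof}
Let $c$ be a color with $|c|\geq1$. By Lemmas \ref{spread} and \ref{uniform}, there are $\Omega(v_c)$ clean blocks $z\in c(x_0)$ through $a_0$. For each of them, $\sigma z$ contains $\sigma a_0$, lies in $c(\sigma x_0)$ and meets $x_0$ in $|c|-1$ points.

Let $c'$ be the most frequent color among the pairs $(x_0,\sigma z)$. Then $|c'|=|c|-1$ and $f_{c'}(x_0,\sigma a_0)=\Omega(v_c)$. Lemma \ref{spread} $(i)$ gives $v_{c'}=\Omega(mv_c)$. Moreover, one pair in $c'$ is joined by an $R$-step followed by a $c$-step, and hence so is every pair in $c'$.

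Apply this $t$ times, starting from the diagonal. The first color obtained is $R$. The last one consists of disjoint pairs, and by Lemma \ref{stable} $(i)$ it contains all of them.
\end{proof}

\section{Determining the lines}\label{lines}
For a block $x$ and a point $a\in x$, the \emph{line} of $x$ at $a$ is the set of points
$$L(x,a)=\{b\notin x: x-a+b\in R(x)\}.$$
So every block has $t$ lines, counted with multiplicity. In this section we put $F=F_R$, $f=f_R$ and $\ell=v_R/t$. Then $f(x,a)=v_R-|L(x,a)|$ for $a\in x$. For $b\notin x$, the number $f(x,b)$ counts the lines of $x$ that contain $b$.

\subsection{The number of lines through a point}
By (\ref{swap}), there is a number $h$ such that
\begin{equation}\label{h}
|L(x,a)|+f(x,b)=h\qquad\text{for all blocks $x$, all $a\in x$ and all $b\in L(x,a)$.}
\end{equation}
By Lemma \ref{uniform}, no line is empty. So (\ref{h}) shows that the sizes of any two lines differ by less than $t$. Hence every line has $\ell+O(1)$ points, and $\ell=\Omega(m)$ by Proposition \ref{many}.

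\begin{prp}\label{k}
There is a positive integer $k=v_R/m+o(1)$ such that, for every block $x$, each point outside $x$ lies in exactly $k$ lines of $x$.
\end{prp}
\begin{proof}
Consider the $n\times m$ matrix
$$Z=F-(v_R-\ell)N-\frac{v_R}{m}J.$$
Its entries are $O(1)$. If the point $b$ lies in $n_b$ blocks, then column $b$ of $Z$ has sum $\ell n_b-v_Rn/m$, which is $o(n)$ by (P2).

The matrices $ZN^T$ and $ZZ^T$ lie in $\mathcal A$. The first has entries $O(1)$ with total sum $o(n^2)$. The second has entries $O(m)$ with total sum $o(mn^2)$. Only $o(n^2)$ pairs are near, so the entries of these matrices on far pairs are $o(1)$ and $o(m)$, respectively. Consequently
$$\|ZN^T\|^2=o(n^2),\qquad\|Z^TZ\|=\|ZZ^T\|=o(mn).$$

Write $N^TN=D+E$, where $D$ is the diagonal part. The diagonal entries of $D$ are at least $n/m$. The entries of $E$ are at most $m^{t-2}$, so $\|E\|\leq m^{t-1}=O(n/m)$ by Proposition \ref{many}. Thus
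$$\frac nm\|Z\|^2\leq\operatorname{tr}(Z^TZD)=\|ZN^T\|^2-\operatorname{tr}(Z^TZE)=o(n^2).$$
The diagonal of $ZZ^T$ is constant, so each row of $Z$ has squared length $o(m)$.

It follows that, for each $x$, all but $o(m)$ points $b$ satisfy $f(x,b)=v_R/m+o(1)$. So the integer $k$ nearest to $v_R/m$ satisfies $k=v_R/m+o(1)$, it is positive, and $f(x,b)=k$ for these points. By (\ref{h}), the function $f(x,\cdot)$ is constant on each line of $x$. A line has $\Omega(m)$ points, so this constant is $k$. Hence $f(x,b)\in\{0,k\}$ for all $b\notin x$.

Finally, each $b\notin x$ lies in a block $y$ far from $x$. Since $(ZN^T)_{xy}=o(1)$, we have $\sum_{u\in y}f(x,u)=tk$. Therefore $f(x,b)=k$.
\end{proof}

\subsection{The lines of adjacent blocks}
For sets of points, we write $U\approx U'$ if $|U\triangle U'|=o(m)$.

\begin{prp}\label{parallel}
Let $(x,x')\in R$, with $x'=x-a+a'$. Then $L(x',a')\approx L(x,a)$, and $L(x',u)\approx L(x,u)$ for every $u\in x\cap x'$.
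\end{prp}
\begin{proof}
For $u\in x_0$ we have $L(\sigma x_0,\sigma u)=\sigma L(x_0,u)\approx L(x_0,u)$ by (P3). So the proposition holds for $(x_0,\sigma x_0)$. We transfer it to the other pairs by two counts.

A block in $R(x)\cap R(x')$ contains $x\cap x'$ or is contained in $x\cup x'$. Hence
$$|L(x,a)\cap L(x',a')|=|R(x)\cap R(x')|+O(1).$$
The number $|R(x)\cap R(x')|$ is the same for all pairs in $R$, and it is $\ell+o(m)$ for $(x_0,\sigma x_0)$. This proves $L(x',a')\approx L(x,a)$.

Next, let $\Sigma$ be the number of pairs of blocks $(y,w)$ with
$$y\in R(x),\qquad|y\cap x'|=t-2,\qquad w\in R(x'),\qquad|w\cap y|=t-1.$$
For given $y$, the number of choices for $w$ depends only on the color of $(x',y)$. So $\Sigma$ is the same for all pairs in $R$.

The possible blocks $y$ are $x-u+b$, with $u\in x\cap x'$ and $b\in L(x,u)\setminus\{a'\}$. The block $w$ then arises from $x'$ by removing $a'$ or $u$ and adding $a$ or $b$. Writing $[\,\cdot\,]$ for the indicator of a condition, we find that $\Sigma$ equals, up to $O(1)$,
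$$\sum_{u\in x\cap x'}\ \sum_{b\in L(x,u)}\Big([a\in L(x',a')]+[a\in L(x',u)]+[b\in L(x',a')]+[b\in L(x',u)]\Big).$$

Put $\iota=[a\in L(x',a')]$. This is $1$ if $R$ is symmetric and $0$ otherwise. The first indicator contributes $(t-1)\iota\ell+O(1)$. The second contributes $(k-\iota)\ell+O(1)$, since $a$ lies in exactly $k$ lines of $x'$. All but $o(m)$ points of $L(x',a')$ lie in $L(x,a)$, and hence in exactly $k-1$ other lines of $x$. So the third contributes $(k-1)\ell+o(m)$.

Therefore the contribution of the fourth indicator,
$$\sum_{u\in x\cap x'}|L(x,u)\cap L(x',u)|,$$
is the same for all pairs in $R$, up to $o(m)$. For $(x_0,\sigma x_0)$ it is $(t-1)\ell+o(m)$. Each of its $t-1$ terms is at most $\ell+O(1)$, so each is $\ell+o(m)$.
\end{proof}

\section{Finishing the proofs of Theorems \ref{main} and \ref{second}}\label{finish}
We now pass from these approximate statements to an exact description, first of the blocks and then of the colors.

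\begin{prp}\label{blocks}
The points can be partitioned into $d=t/k$ sets $P_1,\ldots,P_d$ of the same size $q$, so that the blocks are all the sets with $k$ points in each $P_i$. Moreover, $L(x,u)=P_i\setminus x$ for $u\in x\cap P_i$.
\end{prp}
\begin{proof}
Fix a block $x_1$, and let $\Lambda_1,\ldots,\Lambda_t$ be its lines. We may assume that each ratio $|\Lambda_i\cap\Lambda_j|/m$ converges. Call a tuple $(u_1,\ldots,u_t)$ \emph{adapted} if its entries form a block $x$ and $L(x,u_i)\approx\Lambda_i$ for all $i$.

By Proposition \ref{parallel}, an adapted tuple stays adapted when $u_i$ is replaced by a point of $L(x,u_i)$. So by Lemma \ref{prim} $(i)$, every block has an adapted ordering. Replacing entries one at a time, we also obtain the following.
\begin{itemize}
\item[$(*)$] Take an adapted tuple and a set $I$ of positions. For all but $o(m^{|I|})$ choices of $(b_i)\in\prod_{i\in I}\Lambda_i$, putting $b_i$ in position $i$ for each $i\in I$ gives an adapted tuple.
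\end{itemize}

\begin{claim}
For all $i,j$, either $\Lambda_i\approx\Lambda_j$ or $|\Lambda_i\cap\Lambda_j|=o(m)$.
\end{claim}
\begin{proof}
Let $i\neq j$ and $|\Lambda_i\cap\Lambda_j|=\Omega(m)$. Then $\Omega(m^t)$ tuples in $\Lambda_1\times\cdots\times\Lambda_t$ have $b_i,b_j\in\Lambda_i\cap\Lambda_j$. By $(*)$, one of them is adapted and stays adapted when $b_i$ and $b_j$ are exchanged. Its block $x$ satisfies $\Lambda_i\approx L(x,b_i)\approx\Lambda_j$.
\end{proof}

Every point outside $x_1$ lies in exactly $k$ of the $\Lambda_i$. So they fall into $d=t/k$ classes under $\approx$, each with $k$ members. Choose pairwise disjoint sets $U_1,\ldots,U_d$ that represent these classes up to $o(m)$ points.

Say that $u$ has \emph{label $i$ in $x$} if $L(x,u)\approx U_i$. Each block has $k$ points with each label. In an $R$-step, the new point takes the label of the removed point, and the other points keep theirs.

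\begin{claim}
A point has the same label in all blocks that contain it.
\end{claim}
\begin{proof}
Consider the $R$-paths of length $t$ from $x_1$. All but $o(m^t)$ of them have the property that each point inserted with label $i$ lies in $U_i$. If such a path ends in a block disjoint from $x_1$, then this block has $k$ points in each $U_i$. By Proposition \ref{many}, every block disjoint from $x_1$ is the end of some $R$-path of length $t$. Only $O(m^{t-1})$ blocks meet $x_1$. Hence
$$n\leq(1+o(1))\,\ell^t/k!^d.$$
Proposition \ref{k} gives $t\ell/m=k+o(1)$. So by (P2), each point lies in at most $(1+o(1))M$ blocks, where $M=k\ell^{t-1}/k!^d$.

Suppose that $b$ has label $i$ in some block. Apply $(*)$ to the other $t-1$ positions of that block. We obtain $(1-o(1))M$ blocks through $b$ whose other points consist of $k-1$ points of $U_i$ and $k$ points of each other $U_j$. A second label would give a second such family, disjoint from the first. Then $b$ would lie in at least $(2-o(1))M$ blocks, which is impossible.
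\end{proof}

Let $P_i$ be the set of points with label $i$. Every block $x$ has $k$ points in $P_i$, and $L(x,u)\subseteq P_i$ for each of these points $u$. A point of $P_i\setminus x$ lies in exactly $k$ lines of $x$, so it lies in all $k$ of these lines. Thus $L(x,u)=P_i\setminus x$. By repeated exchanges, every set with $k$ points in each $P_i$ is a block. Finally, (\ref{h}) gives $|P_i|=h$ for all $i$.
\end{proof}

Note that $q=m/d\to\infty$. The next proposition completes the proof of Theorem \ref{main}.

\begin{prp}\label{colors}
The configuration $\mathfrak X$ is a Cameron sandwich with parameters $(q,k,d)$.
\end{prp}
\begin{proof}
Let $x,z$ be blocks. Replace a point of $x\setminus z$ by a point of the same part outside $x\cup z$. By Proposition \ref{blocks} and Lemma \ref{stable} $(ii)$, all but $o(m)$ choices preserve the color of $(x,z)$. By transposition, the same holds for a point of $z\setminus x$.

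Replacing all these points in turn, we see that a proportion $1-o(1)$ of the pairs with intersection $x\cap z$ have the color of $(x,z)$. This is true for every pair $(x,z)$. So the color of $(x,z)$ depends only on the set $x\cap z$, and we denote it by $\chi(x\cap z)$.

Now let $I$ be a subset of a block with $|I\cap P_i|<k$, and let $a,a'\in P_i\setminus I$ be distinct. Choose a block $x\supseteq I\cup\{a\}$ that avoids $a'$, and put $x'=x-a+a'$. Choose a block $z$ with $z\cap(x\cup x')=I$, and put $c=\chi(I\cup\{a\})$. The number of $w\in R(z)$ with $(x,w)\in c$ is
$$\sum_{j=1}^d\ \sum_{e\in(x\setminus I)\cap P_j}\big(k-|I\cap P_j|\big)\,[\chi(I\cup\{e\})=c].$$
The pairs $(x,z)$ and $(x',z)$ both have color $\chi(I)$, so this number does not change when $x$ is replaced by $x'$. Comparing the two sums gives $\chi(I\cup\{a'\})=c$. Hence $\chi$ is unchanged when a point is exchanged within its part. That is, the profile determines the color.

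For the other direction, let $\pi(x,z)$ be the partition of $t-|x\cap z|$ with parts $k-|x\cap z\cap P_i|$. Its size is determined by the color. We show by induction on the size that $\pi(x,z)$ itself is determined by the color. This is clear for size at most $1$.

Consider the blocks $w\in R(z)$ with $|x\cap w|=|x\cap z|+1$. For the partitions $(2)$ and $(1,1)$ there are $4$ and $2$ of them, respectively, which settles size $2$. In general, the partitions $\pi(x,w)$ are exactly those obtained by removing one box from the diagram of $\pi(x,z)$. By induction, the color of $(x,z)$ determines this set of partitions. If it has two or more members, then their union is $\pi(x,z)$. Otherwise $\pi(x,z)$ is a rectangle, and a rectangle of size at least $3$ is determined by what remains after its corner is removed. So the color determines the profile up to order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
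Suppose that there are counterexamples $\mathfrak X'$ with $q\to\infty$, and let $\mathfrak X$ be the corresponding primitive sandwiches. Their rank is at most $(k+1)^d$, and we may assume that it is at least $3$. A transposition in $P_1$ induces an automorphism of $\mathfrak X$ that moves $o(n)$ vertices. So all of the above applies to $\mathfrak X$. We check that it also applies to $\mathfrak X'$, which is primitive because primitivity depends only on the intersection numbers.

The numbers $\kappa$, $\mu$ and $\lambda_c$ are the same for both configurations, and Lemmas \ref{cliques} and \ref{types} do not use $\sigma$. By (\ref{round}), the numbers $t_s$ agree on corresponding colors. So Proposition \ref{one} $(i)$, (P1) and (P2) hold for $\mathfrak X'$, with the same $t$, the same sizes $|c|$, and the same $m$ up to a factor $1+o(1)$. In $\mathfrak X'$ we use the color that corresponds to $R$.

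Lemma \ref{spread} $(i)$ needs only (P1) and (P2). The conclusions of Lemma \ref{stable} and Proposition \ref{many} are statements about intersection numbers, so they carry over. In Lemma \ref{uniform} and Proposition \ref{parallel}, the automorphism serves only to evaluate quantities that those proofs express through intersection numbers, up to the stated errors. So these results carry over as well. The remaining arguments do not use $\sigma$.

Hence $\mathfrak X'$ is a Cameron sandwich for infinitely many terms. Its parameters are given by $k=v_R/m+o(1)$, $d=t/k$ and $v_R=t(q-k)$, so they equal those that the proof produces for $\mathfrak X$.

It remains to see that these are the given parameters of $\mathfrak X$. The vertices of $\mathfrak X$ that contain a given element of $P_1\cup\cdots\cup P_d$ form a maximal clique of $\Gamma$. These cliques have equal size, and $kd$ of them cover $\Gamma[x]$. A large clique meets one of them in more than $\mu$ vertices, so it equals that clique by Lemma \ref{cliques} $(i)$. Thus $t=kd$, $m=dq$ and $v_R=kd(q-k)$. So $\mathfrak X'$ is not a counterexample.

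Finally, $C(q,k,d)$ is primitive, and a sandwich with the same parameters and the same rank is equal to it.
\end{proof}

\begin{remark}
The bound on the rank provides the color of valency $n-o(n)$, and it keeps the errors small along the paths of Lemma \ref{prim} $(i)$. The Hamming scheme $C(q,1,d)$ has no such color when $d$ is much larger than $q$. So a constant independent of the rank would require a different way of finding the fat vertices.
\end{remark}

\end{document}
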